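\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\scr}[1]{\mathscr{#1}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tB}{\widetilde B}
\newcommand{\MNA}{\mathrm{M}^{\mathrm{NA}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
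\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title[Semistability and optimal symplectic connections]{Semistability of holomorphic submersions and optimal symplectic connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a polarised holomorphic submersion with a relatively cscK degeneration is semistable, in the sense of Dervan--Sektnan, if and only if it admits an optimal symplectic connection with at most logarithmic singularities over a subset of codimension two in the base. Over a curve the connection is smooth. Earlier existence results for K-semistable fibres concern stable deformations of a known solution; for deformations we show that stability is not needed.

The degeneration on which the equation is solved is found by minimising a Donaldson--Futaki invariant, and it may have order greater than one. We construct stable fibrations which show that neither the higher order nor the singularities can be avoided.
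\end{abstract}

\maketitle

\section{Introduction}

A moment map is expected to have a zero precisely on those complex orbits that satisfy an algebro-geometric stability condition. In finite dimensions this is the Kempf--Ness theorem, and for holomorphic vector bundles it is the Hitchin--Kobayashi correspondence \cite{UY}. Dervan--Sektnan extended both sides of the latter to polarised holomorphic submersions $(Y,H)\to(B,L)$ whose fibres have constant scalar curvature K\"ahler (cscK) metrics. The canonical metrics are the \emph{optimal symplectic connections} \cite{DS1}, and the algebraic condition is \emph{stability of fibrations} \cite{DS2}. They conjectured that existence is equivalent to polystability and proved that it implies semistability. Hallam \cite{Hal} strengthened this implication, and McCarthy \cite{McC} related the isotrivial case to principal bundles.

The cscK condition on the fibres is not open, and Ortu \cite{O1} extended the equation to K-semistable fibres. One assumes that $Y$ has a degeneration $\m X\to B\times S$ to a fibration $X\to B$ with cscK fibres, and looks for a fibrewise cscK form $\omega$ on $X$ with
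\begin{equation}\label{eq:OSC}
p_E\big(\Delta_{\m V}\Lambda_{\omega_B}\omega_{\m H}+\Lambda_{\omega_B}\rho_{\m H}\big)+\frac\lambda2\,\nu=0 .
\end{equation}
Here $\lambda>0$, and $\nu$ is quadratic in the fibrewise Kodaira--Spencer class $v$ of $\m X$. We say that $Y$ admits an optimal symplectic connection if \eqref{eq:OSC} can be solved for some $\m X$. The main theorem of \cite{O2} states that a stable small deformation of a fibration with an optimal symplectic connection again admits one. Ortu--Sektnan \cite{OS} have recently allowed a small change of $L$ as well. Both results start from a known solution.

In this paper we decide when a solution exists, with no reference solution. This requires two additions to the definition, both of which we show to be necessary. First, the fibres of $\m X$ may begin to vary only at order $s^d$, and $v$ is then the leading term; the case considered in \cite{O1,O2} is $d=1$. Second, a \emph{tame} solution may have logarithmic singularities over a subset of $B$ of codimension at least two. Precise definitions are given in \S\ref{sec:defOSC}. Our main result is the following.

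\begin{theorem}\label{thm:main}
Let $(Y,H)\to(B,L)$ be a polarised holomorphic submersion that has a relatively cscK degeneration. Fix a K\"ahler form $\omega_B\in c_1(L)$ and $\lambda>0$. The following are equivalent:
\begin{enumerate}
\item $Y\to B$ is semistable;
\item $W_1\ge0$ for every fibration degeneration that is a relatively cscK degeneration outside a subset of $B$ of codimension at least two;
\item $Y\to B$ admits a tame optimal symplectic connection.
\end{enumerate}
The degeneration in (3) can be taken $\bb C^*$-equivariant. In particular, if $B$ is a curve, then $Y\to B$ admits a smooth optimal symplectic connection if and only if it is semistable.
\end{theorem}

Polystability is not necessary, already for projective bundles: a semistable bundle on a curve degenerates to its graded object, and \eqref{eq:OSC} is then the Hermite--Einstein equation for that object. For deformations of a smooth solution, we obtain smooth solutions in every dimension without assuming stability.

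\begin{theorem}\label{thm:def}
Let $\m X^t$ be a holomorphic family of equivariant relatively cscK degenerations of order $d$ of fibrations $Y^t\to B$, parametrised by a complex manifold. Assume that $\dim\Aut(X^t_b,H_X)$ is independent of $(b,t)$. If \eqref{eq:OSC} has a smooth solution for $\m X^0$, then $Y^t$ admits a smooth optimal symplectic connection, of some order, for all $t$ near $0$.
\end{theorem}

It is natural to hope that every stable fibration admits a smooth optimal symplectic connection of order one. This fails in two ways.

\begin{theorem}\label{thm:ex}
\begin{enumerate}
\item Over $\bb P^1$ there is a family as in Theorem \ref{thm:def}, with $d=1$, such that for $t\ne0$ the fibration $Y^t$ is stable and admits an optimal symplectic connection of order two, but none of order one.
\item Over $\bb P^2$ there is a stable fibration that has a relatively cscK degeneration and admits no smooth optimal symplectic connection of any order.
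\end{enumerate}
\end{theorem}

Thus, if deformations are understood as in Theorem \ref{thm:def}, the conclusion of \cite[Theorem 1.1]{O2} has to be read with higher orders allowed. The fibres in these examples are not cscK, so the examples do not contradict the conjecture of \cite{DS2} for relatively cscK fibrations. We keep throughout the standing assumption of \cite{O1,O2} that some relatively cscK degeneration exists, since otherwise \eqref{eq:OSC} is not defined.

We now describe the proof of Theorem \ref{thm:main}, which has three steps. First, for a fixed degeneration we write \eqref{eq:OSC} as a vortex equation for the pair $(X,v)$, and solve it when the pair is stable. The equation is a twisted form of those of Banfield \cite{Ban} and Mundet i Riera \cite{Mun}. We solve it by the methods of Uhlenbeck--Yau \cite{UY}, Simpson \cite{Sim1} and Bando--Siu \cite{BS}.

The second step, which contains the main new idea, is to choose the degeneration. We minimise $W_1$ over the filtrations that degenerate $Y$ to a relatively cscK fibration with order at least one. For a fixed flag this is a linear programme, and only finitely many polyhedra occur. Semistability of $Y$ then implies that the minimum is attained, and a suitable minimiser gives a stable pair. The constraint is the one in Kempf's theory \cite{Kem} and in the filtrations of \cite{HKKP,IN}, where a norm is minimised instead. The outcome is analogous to Simpson's filtrations of flat bundles with semistable graded object \cite{Sim2}.

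Finally, we deduce semistability from a solution through a lower bound for a twisted Calabi functional, following the strategy of \cite{DS2}.

\subsection*{Outline}
Section \ref{sec:prelim} contains the definitions. In Section \ref{sec:vortex} we study the equation for a fixed degeneration, and in Section \ref{sec:filt} we vary the degeneration. Theorems \ref{thm:main} and \ref{thm:def} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:ex} in Section \ref{sec:ex}. Appendix \ref{app} classifies certain test configurations needed for the examples.

\section{Preliminaries}\label{sec:prelim}

The base $B$ is a connected projective manifold of dimension $n$, and the fibres are connected of dimension $m$. We suppress factors of $2\pi$, write $i\del\delbar\phi$ for the curvature of a metric $\phi$ on a line bundle, and put $\Delta=-\Lambda i\del\delbar$. We replace $H$ and $L$ by multiples when convenient, which only rescales $\lambda$.

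An open subset of $B$ is \emph{big} if its complement is a subvariety of codimension at least two. A \emph{modification} $\tB\to B$ is a composition of blow-ups with smooth centres. We write $Z\subset B$ for the image of its exceptional divisor and $B^\circ=B\setminus Z$.

\subsection{Optimal symplectic connections}\label{sec:defOSC}

\begin{definition}
A polarised submersion $(X,H_X)\to B$ is \emph{relatively cscK} if each fibre has a cscK metric in $c_1(H_X)$ and $\dim\Aut(X_b,H_X)$ is constant. A \emph{relatively cscK degeneration} of $Y$ is a polarised submersion $\m X\to B\times S$, with $S$ a disc, such that $\m X_s\cong Y$ over $B$ for $s\neq0$ and $X=\m X_0$ is relatively cscK. It is \emph{equivariant} if $S=\bb C$ and the action of $\bb C^*$ lifts.

It has \emph{order $d$} if each polarised family $\m X_b\to S$ is trivial modulo $s^d$. In that case $v_b\in H^1(X_b,T^{1,0}X_b)$ denotes the Kodaira--Spencer class at order $s^d$. The integer $d\geq 1$ is part of the data, and $v$ may vanish.
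\end{definition}

A relatively K\"ahler form $\omega$ splits the tangent bundle into vertical and horizontal parts. Let $\rho$ be the curvature of the metric that it induces on the relative anticanonical bundle, and put $\Theta=\Delta_{\m V}\Lambda_{\omega_B}\omega_{\m H}+\Lambda_{\omega_B}\rho_{\m H}$. By \cite{DS1},
\begin{equation}\label{eq:scal}
\Scal(\omega+k\omega_B)=\Scal_{\m V}(\omega)+k^{-1}\big(\Scal(\omega_B)+\Theta\big)+O(k^{-2}).
\end{equation}
If $\omega$ is fibrewise cscK, $p_E$ denotes the fibrewise $L^2$-projection onto the real holomorphy potentials of mean zero.

Let $\widetilde H^1_b$ be the space of $\delbar$-closed, $\omega_b$-compatible infinitesimal deformations of $X_b$ that are orthogonal to the image of $\m D=\delbar\nabla^{1,0}$. The class $v_b$ lifts to $\widetilde H^1_b$. The ambiguity comes from $H^{0,1}(X_b)$, on which the connected automorphism group acts trivially. For a path $J_t$ of compatible almost complex structures tangent to the lift, put
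\[
\nu(b)=\frac{d^2}{dt^2}\Big|_{t=0}p_E\Scal(\omega_b,J_t).
\]
This is a multiple of the moment map for the linear action on $\widetilde H^1_b$ \cite[\S2]{O1}, so it does not depend on the lift. It is smooth in $b$ because $\ker\m D$ has constant dimension.

\begin{definition}
A \emph{smooth optimal symplectic connection of order $d$} on $Y$ is a relatively cscK degeneration of order $d$, together with a fibrewise cscK form $\omega\in c_1(H_X)$ on $X$ that solves \eqref{eq:OSC}.

A \emph{tame} optimal symplectic connection is a relatively cscK degeneration, of some order, of the pull-back of $Y$ to a modification $\tB$, together with a solution $\omega=\omega_0+i\del\delbar\varphi$ of \eqref{eq:OSC} over $B^\circ$. Here $\omega_0$ is smooth on $X$, and the oscillation of $\varphi$ on $X_b$ is $O(1+|\log\operatorname{dist}(b,Z)|)$.
\end{definition}

Over a curve, tame and smooth mean the same thing.

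\subsection{Stability of fibrations}

Let $(\m X,\m A)$ be a compactified normal ample test configuration for a polarised manifold $(X,A)$ of dimension $p$, with average scalar curvature $\widehat S$. For a divisor $D$ on $X$ put
\[
\DF=\frac1{A^p}\Big(K_{\m X/\bb P^1}\cdot\m A^p+\frac{\widehat S}{p+1}\m A^{p+1}\Big),\qquad
\mathrm J_D=\frac1{A^p}\Big(D\cdot\m A^p-\frac{p\,D\cdot A^{p-1}}{(p+1)A^p}\m A^{p+1}\Big),
\]
where $D\cdot\m A^p$ is computed on a model that dominates $X\times\bb P^1$. Replacing $K_{\m X/\bb P^1}$ by $K_{\m X/\bb P^1}+\m X_{0,\mathrm{red}}-\m X_0$ in $\DF$ gives $\MNA$. We have $\MNA\le\DF$, with equality exactly when $\m X_0$ is reduced. This can be achieved by a base change and normalisation, under which $\MNA$ is homogeneous \cite[\S7]{BHJ1}.

A smooth $S^1$-invariant positive metric on $\m A$ gives a ray $\phi_t$ of metrics on $A$. Fix $C_{\m X}$ with $\sup|\phi_t-\phi_0|\le C_{\m X}t+O(1)$.

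\begin{lemma}\label{lem:calabi}
Let $\Omega\in c_1(A)$ be K\"ahler and let $\alpha\in c_1(D)$ be semipositive. If $c$ is the mean of $\Scal(\Omega)-\Lambda_\Omega\alpha$, then
\[
\MNA+\mathrm J_D\ge-\frac{C_{\m X}}{A^p}\int_X|\Scal(\Omega)-\Lambda_\Omega\alpha-c|\,\Omega^p .
\]
\end{lemma}

\begin{proof}
The $\alpha$-twisted Mabuchi functional is convex along weak geodesics, and its initial slope is bounded below by the usual first variation \cite[\S3]{BB}. Apply this to the geodesic from $\Omega$ to $\phi_t$, whose velocity is bounded by $C_{\m X}t+O(1)$. Then divide by $t$ and let $t\to\infty$. The slope of the functional along $\phi_t$ is $\MNA+\mathrm J_D$ by \cite[\S3]{BHJ2}.
\end{proof}

A \emph{fibration degeneration} of $Y$ is a normal variety $\m Y$ with an equivariant projective morphism to $B\times\bb C$, an equivariant relatively ample $\bb Q$-line bundle $\m H$, and an identification of the fibre over $1\in\bb C$ with $(Y,H)$. As in \cite{DS2}, we require flatness over $\bb C$ only, so that subsheaves give degenerations. Normality is no restriction, since normalising does not increase $\DF$. Write
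\[
\DF(\m Y,\m H+kL)=W_0+k^{-1}W_1+O(k^{-2}).
\]

\begin{definition}[\cite{DS2,Hal}]
The fibration is \emph{semistable} if $W_0\ge0$ for every $\m Y$, and $W_1\ge0$ whenever $W_0=0$. It is \emph{stable} if in addition $W_0=W_1=0$ only when $\m Y$ is trivial over a big open set.
\end{definition}

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item If $D$ is pulled back from $B$, then $\mathrm J_D(\m Y,\m H+kL)=O(k^{-2})$.
\item Let $C$ be a general complete intersection curve in $|L|$. Then $W_0$ is the Donaldson--Futaki invariant of a general fibre, and $W_1(\m Y)=nW_1(\m Y|_C)$. If $\m Y|_C$ is smooth and $\m H$ is a line bundle, then $W_1$ lies in a discrete subgroup of $\bb Q$ that depends only on the intersection numbers of $(Y,H,L)$.
\item Suppose that a degeneration over $\tB$ agrees with $\m Y$ over $B^\circ$. Then its invariant $W_1$, taken with respect to ample classes $L_\delta\to L$, tends to $W_1(\m Y)$.
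\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=m+n$. Since $D\cdot L^{n-1}$ is numerically a multiple of $L^n$, in (1) we may take $D=L$. The two terms of order $k^{-1}$ then cancel, because $\frac n{p+1}\binom{p+1}n=\binom p{n-1}$.

By (1) for $D=K_B$, we may compute $W_0$ and $W_1$ using canonical classes $K$ relative to $B$. Expanding the binomials shows that, up to $O(k^{-2})$, $\DF$ is a rational function of $n/k$ and of the intersection numbers of $K$ and $\m H$ (or $H$) with $L^n$ and $L^{n-1}$. This function depends only on $m$, and the only denominator in its expansion is a power of $H^m\cdot L^n$. This gives (2) and (3).
\end{proof}

\section{Optimal symplectic connections as vortices}\label{sec:vortex}

\subsection{The equation}

Let $X\to B$ be relatively cscK, embedded in the bundle of lines $\bb P(\m E_X)$, where $\m E_X=(\pi_*H_X)^*$. In a local frame $\m E_X$ has fibre $\mathsf E$. The Hilbert point of $X_b$ is spanned by a vector $x(b)$ in a representation $\mathsf W=\Lambda^p\Sym^j\mathsf E$ of $\Gamma=GL(\mathsf E)$.

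Let $G$ be the identity component of the stabiliser of the vector $x=x(b_0)$. It is a finite cover of the connected group of automorphisms of $X_{b_0}$ that lift to $H_X$, so it is reductive. A \emph{slice} at $x$ is a $G$-invariant complement $N$ of $\mf{gl}\cdot x$ in $\mathsf W$. The map
\begin{equation}\label{eq:slice}
\Gamma\times^GN\to\mathsf W,\qquad[g,z]\mapsto g(x+z),
\end{equation}
is a local isomorphism near $[1,0]$. We can therefore choose the frame so that $x(b)\in x+N$. The Lie algebra of the stabiliser of $x(b)$ is then contained in $\mf g$, and equals $\mf g$ by dimension. So $G$ and $N$ may be taken locally constant.

For the same reason, a degeneration of order $d$ is given in a suitable local frame by $x(b)+z(b,s)$, where $z\in N$ and $z=O(s^d)$. We also write $\mf g\subset\operatorname{End}\m E_X$ for the resulting bundle of Lie algebras.

Let $\phi$ be a fibrewise cscK metric on $H_X$; these exist by \cite[Lemma 3.8]{DS1}. Let $h$ be the induced $L^2$-metric on $\m E_X$, and let $\mf p\subset\mf g$ consist of the $h$-Hermitian elements. For a section $u$ of $\mf p$, define fibrewise
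\[
\phi_u=(e^{u/2})^*\phi,\qquad f_u=\frac d{dt}\Big|_{t=0}\phi_{tu}.
\]
The $L^2$-metric of $\phi_u$ is $he^u$. By uniqueness of cscK metrics \cite{BB} (see \cite[\S2]{Hal}), every fibrewise cscK metric is of the form $\phi_u$, up to a function on $B$. These metrics are thus the sections of a bundle of symmetric spaces $G/K$.

We have $\phi_u-\phi=\int_0^1(e^{tu/2})^*f_u\,dt$, and the extrema of $f_u$ are fixed points. Hence $\phi_u-\phi$ has the same oscillation as $f_u$, and tameness means that $|u|=O(1+|\log\operatorname{dist}(\cdot,Z)|)$.

Define a form $q$ and sections $\Phi,\mu$ of $\mf p$ by
\begin{gather*}
q(u,w)=2\int_{X_b}f_u\,\Delta_{\m V}f_w\,\omega^m,\\
q(\Phi,w)=-\int_{X_b}f_w\,p_E\Theta\,\omega^m,\qquad
q(\mu,w)=-\frac\lambda2\int_{X_b}f_w\,\nu\,\omega^m .
\end{gather*}
Extend $q$ bilinearly to $\mf g$ and put $|w|^2=q(w,w^*)$. Equation \eqref{eq:OSC} becomes
\[
\theta:=\Phi+\mu=0 .
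\]
We write $\Phi(u)$, $\mu(u)$, $\theta(u)$ for the corresponding sections of $\mf g$ defined by $\phi_u$. Note that $\Phi$ is the contraction with $\omega_B$ of a smooth form that does not depend on $\omega_B$.

Since $\nu$ is a linear moment map,
\begin{equation}\label{eq:mu}
q(\mu(u),w)=\langle e^uw\,v,v\rangle ,
\end{equation}
for a positive multiple of the $L^2$-product on $\widetilde H^1_b$. The sign is the one for which the two terms of the linearised equation have the same sign \cite[\S5.3]{O1}.

\begin{lemma}\label{lem:gauge}
The form $q$ is $G$-invariant, locally constant and independent of $\phi$. If $\del$ is the $(1,0)$-part of the Chern connection of $h$, then
\[
\Phi(u)=\Phi(0)+i\Lambda\delbar(e^{-u}\del e^u).
\]
\end{lemma}

\begin{proof}
Work locally, with $G$ constant. The isometry groups of $\phi$ are maximal compact subgroups, so $\phi=g^*\phi_0$ for a smooth map $g$ to $G$ and a fibrewise cscK metric $\phi_0$ that is invariant under a fixed $K$.

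For $\phi_0$ and constant $u$, the forms $(\omega+f_u)^{m+2}$ and $(\rho+\Delta_{\m V}f_u)(\omega+f_u)^{m+1}$ are equivariantly closed. The degree zero parts of their fibre integrals are therefore constant. Since the fibres are cscK, this shows that $q(u,u)$ is constant. As $q$ is $K$-invariant it is $G$-invariant, and so it is the same for $\phi$.

The section $\Phi(\phi_0)$ is $K$-invariant, hence central. Put $\mathsf h=g^\dagger g$, where $\dagger$ is the adjoint defined by $K$. It suffices to prove that
\[
\Phi(\phi)=\Phi(\phi_0)+i\Lambda\delbar(\mathsf h^{-1}\del\mathsf h).
\]
Both sides are equivariant under holomorphic maps to $G$. At a given $b_0$ we may therefore assume that $\mathsf h=e^w$ with $w=O(|b-b_0|^2)$, so that $\phi=\phi_0+f_w+O(|b-b_0|^4)$. Along $X_{b_0}$ the two metrics have the same vertical part and the same horizontal distribution. The term $\Lambda\omega_{\m H}$ changes by $-f_{\Delta w}$, and $\Lambda\rho_{\m H}$ changes by $-\Delta_{\m V}f_{\Delta w}$. So $\Phi$ changes by $\Delta w$, as required.
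\end{proof}

Put $\psi(x)=(e^x-1)/x$. Since $e^{-u}\del e^u=\psi(-\ad u)\del u$, the lemma gives
\begin{equation}\label{eq:basic}
q(\Phi(u)-\Phi(0),u)=\tfrac12\Delta|u|^2+\langle\psi(\ad u)\delbar u,\delbar u\rangle .
\end{equation}
By \eqref{eq:mu} we have $q(\mu(u)-\mu(0),u)\ge0$. Also $\psi>0$, and $\delbar|u|$ involves only the component of $\delbar u$ in $\ker\ad u$. Hence, where $u\ne0$,
\begin{equation}\label{eq:kato}
\tfrac12\Delta|u|^2\le|u|\,\Delta|u|\le q(\theta(u)-\theta(0),u).
\end{equation}
If $\xi$ is a holomorphic section of $\mf p$ that commutes with $u$, then
\begin{equation}\label{eq:central}
q(\Phi(u)-\Phi(0),\xi)=\Delta q(u,\xi).
\end{equation}

\subsection{Reductions}

For the rest of this section, $X$ is the central fibre of a degeneration over a modification $\tB$. We fix a holomorphic section $\xi$ of $\mf p$ with $\xi v=v$, or else $\xi=0$, and write $\mf l\subset\mf g$ for its centraliser. The flow of $i\xi$ multiplies $v$ by a unit scalar, so $\theta(u)\in\mf l$ when $u\in\mf l$. Integrals are over $B^\circ$ with respect to $\omega_B^n$, unless stated otherwise.

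\begin{definition}
A \emph{reduction} is a section $\eta$ of $\mf l\cap\mf p$, over a dense Zariski open set, with the following properties. Its eigenvalues on $\m E_X$ are constant, and for each $a$ the eigenspaces with eigenvalue at least $a$ span a coherent algebraic subsheaf. It is \emph{compatible} if $v$ has only nonnegative weights for $\eta$. Its \emph{degree} is
\[
\deg\eta=\int-q(\Phi,\eta)+\big\langle(\ad\eta)^{-1}\delbar\eta,\delbar\eta\big\rangle .
\]
\end{definition}

Here $\delbar\eta$ has only positive weights for $\ad\eta$. The integral converges, because $\eta$ is smooth on a modification on which the subsheaves become subbundles. By \eqref{eq:mu},
\begin{equation}\label{eq:CW}
\deg\eta=\int-q(\theta,\eta)+\langle\eta v,v\rangle+\big\langle(\ad\eta)^{-1}\delbar\eta,\delbar\eta\big\rangle .
\end{equation}
If $\theta=0$ and $\eta$ is compatible, it follows that $\deg\eta\ge0$, with equality only if $\eta$ is holomorphic and $\eta v=0$.

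\subsection{The continuity method}

Choose an effective divisor on $\tB$, with support the preimage of $Z$, whose negative is relatively ample. From its canonical section we obtain a function $\varrho\ge1$ on $B^\circ$, comparable to $1+|\log\operatorname{dist}(\cdot,Z)|$, such that $\widetilde\omega=A\omega_B-i\del\delbar\varrho$ is K\"ahler on $\tB$ for some integer $A$. If $Z$ is empty, take $\varrho=1$. Put $\omega_\delta=\omega_B+\delta\widetilde\omega$, and use the subscript $\delta$ for quantities computed with $\omega_\delta$.

We shall use cut-off functions $\chi_r$ that vanish near $Z$, equal $1$ outside its $r$-neighbourhood, and satisfy $|\Delta\chi_r|\le Cr^{-2}$. Since $Z$ has real codimension at least four, $\int\varrho^2|\Delta\chi_r|\to0$ as $r\to 0$.

\begin{proposition}\label{prop:approx}
For $\eps,\delta\in(0,1]$ there is a smooth section $u_{\eps,\delta}$ of $\mf l\cap\mf p$ on $\tB$ with $\theta_\delta(u_{\eps,\delta})+\eps u_{\eps,\delta}=0$ and $|u_{\eps,\delta}|\le C\varrho+C/\eps$. Along a sequence $\delta\to0$ it converges smoothly on $B^\circ$ to a solution $u=u_\eps$ of $\theta(u)+\eps u=0$, which satisfies
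\begin{gather}
|u|\le C\big(\varrho+\|u\|_{L^1}\big),\label{eq:sup}\\
\int q(\Phi(0),u)+\langle\psi(\ad u)\delbar u,\delbar u\rangle+\langle e^uu\,v,v\rangle\le0 .\label{eq:int}
\end{gather}
The constants do not depend on $\eps$ or $\delta$.
\end{proposition}

\begin{proof}
For $t\in[0,1]$ consider the equation
\[
\Ad(e^{u/2})\theta_\delta(u)+\eps u=(1-t)\theta_\delta(0)
\]
for sections of $\mf l\cap\mf p$. Its principal part is a Laplacian multiplied by the invertible endomorphism $e^{\ad u/2}\psi(-\ad u)$. It is therefore a fixed point problem for a compact map on $C^{1,\alpha}$.

By \eqref{eq:kato} and the maximum principle, $\eps|u|\le t\sup|\theta_\delta(0)|$. Then $he^u$ is uniformly equivalent to $h$, and its mean curvature is bounded by Lemma \ref{lem:gauge}. These two bounds give interior $W^{2,p}$ bounds for every $p$, by the Bando--Siu estimate \cite[Proposition 1]{BS} (see \cite[Theorem C.1]{JW}). At $t=0$ the only solution is $u=0$, and by \eqref{eq:kato} the linearisation there is at least $\eps$. The Leray--Schauder degree is thus nonzero, and there is a solution for $t=1$.

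We have $|\theta_\delta(0)|\le C_1\tr_{\omega_\delta}\widetilde\omega+C$ and $\Delta_\delta\varrho\ge\tr_{\omega_\delta}\widetilde\omega-An$. So \eqref{eq:kato} gives
\[
\Delta_\delta(|u|-C_1\varrho)+\eps|u|\le C
\]
on $B^\circ$, where $u\neq0$. The maximum principle yields $|u|\le C_1\varrho+C/\eps$, and the interior estimates give the limit $u_\eps$.

The function $(|u_\eps|-C_1\varrho)_+$ is bounded, and its Laplacian is at most $C$ on $B^\circ$. Using $\chi_r$, the same inequality holds weakly on $B$, and Green's formula gives \eqref{eq:sup}.

Finally, integrate \eqref{eq:basic} over $(\tB,\omega_\delta)$ and let $\delta\to0$. The first term in \eqref{eq:int} converges by dominated convergence, since $|\Phi_\delta(0)|\,\omega_\delta^n\le C\widetilde\omega^n$. The other two are bounded below, so Fatou's lemma applies to them.
\end{proof}

\begin{proposition}\label{prop:bounded}
If $\|u_\eps\|_{L^1}$ is bounded as $\eps\to0$, then \eqref{eq:OSC} has a tame solution $\phi_u$ with $u\in\mf l$. Conversely, if it has any tame solution, then $\|u_\eps\|_{L^1}$ is bounded.
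\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:sup} and the interior estimates. For the second, let $\phi_{u_*}$ be a tame solution, and write it as $(\phi_{u_\eps})_w$. By \eqref{eq:kato} with base point $\phi_{u_\eps}$, we have $\frac12\Delta|w|^2\le\eps\,q(u_\eps,w)$. Since $G/K$ has nonpositive curvature, $|u_*|^2\ge|u_\eps|^2+|w|^2+2q(u_\eps,w)$. Hence
\[
\Delta|w|^2\le\eps\big(|u_*|^2-|u_\eps|^2\big).
\]
As $|w|=O(\varrho)$, integrating against $\chi_r$ gives $\|u_\eps\|_{L^2}\le\|u_*\|_{L^2}$.
\end{proof}

\begin{proposition}\label{prop:HK}
Suppose that every compatible reduction has $\deg\eta\ge0$, with equality only if $\eta$ is a holomorphic section of the centre of $\mf l$ and $\eta v=0$. Then \eqref{eq:OSC} has a tame solution, which is smooth if $\tB=B$.
\end{proposition}

\begin{proof}
We follow \cite[\S5]{Sim1}. Suppose that $l_j=\|u_{\eps_j}\|_{L^1}\to\infty$, and put $w_j=u_{\eps_j}/l_j$. Then $|w_j|\le C\varrho/l_j+C$ by \eqref{eq:sup}, and \eqref{eq:int} reads
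\[
\int q(\Phi(0),w_j)+\langle l_j\psi(l_j\ad w_j)\delbar w_j,\delbar w_j\rangle+\langle e^{l_jw_j}w_jv,v\rangle\le0 .
\]
The first term is bounded, and the third integrand is at least $-|v|^2/l_j$. As $l\to\infty$, the function $l\psi(lx)$ increases to $-1/x$ for $x<0$ and to $+\infty$ for $x\ge0$.

It follows that a subsequence of $w_j$ converges, weakly in $W^{1,2}_{\mathrm{loc}}(B^\circ)$ and almost everywhere, to a bounded section $-\eta$. By dominated convergence $\|\eta\|_{L^1}=1$. In the second term, replace $l_j$ by a fixed $l$, use weak lower semicontinuity, and then let $l\to\infty$. Apply Fatou's lemma to the third term. We find that almost everywhere $\delbar\eta$ has only positive weights for $\ad\eta$ and $v$ has only nonnegative weights for $\eta$, and that the integral defining $\deg\eta$ is at most zero.

In particular $\delbar\tr\eta^p=0$ for all $p$, so the eigenvalues of $\eta$ are constant. The projection $\pi_a$ onto the eigenvalues at least $a$ is locally $W^{1,2}$ and satisfies $(1-\pi_a)\delbar\pi_a=0$. By the regularity theorem of \cite{UY} it defines a coherent subsheaf on $B^\circ$. The ratios of its Pl\"ucker coordinates extend meromorphically across $Z$ by Levi's theorem, so the subsheaf is algebraic.

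Thus $\eta$ is a compatible reduction with $\deg\eta\le0$. By hypothesis it is holomorphic and central, $\eta v=0$ and $\deg\eta=0$. Being bounded, it extends to $\tB$. By \eqref{eq:mu} and \eqref{eq:central},
\[
\eps\int_{\tB}q(u_{\eps,\delta},\eta)\,\omega_\delta^n=-\int_{\tB}q(\Phi_\delta(0),\eta)\,\omega_\delta^n\longrightarrow\deg\eta=0\qquad(\delta\to0).
\]
Hence every $w_j$ is orthogonal to $\eta$, which is impossible since $w_j\to-\eta\neq0$. So $\|u_\eps\|_{L^1}$ is bounded, and Proposition \ref{prop:bounded} applies.
\end{proof}

\section{Filtrations and degenerations}\label{sec:filt}

\subsection{Charts}

Filtrations of $\mathsf E$ are decreasing and indexed by $\bb R$. A \emph{splitting} of $\m F$ is a diagonalisable endomorphism $\xi$ with real eigenvalues, such that $\m F^a$ is the sum of the eigenspaces with eigenvalue at least $a$. The subscript $>0$ denotes the part of a representation on which $\xi$ has positive weights. The group $\exp\mf{gl}_{>0}$ acts simply transitively on the splittings.

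We use two standard facts about a reductive subgroup $G\subset\Gamma$. Two filtrations that have splittings in $\mf g$ have commuting splittings in $\mf g$. Two splittings in $\mf g$ of the same filtration are conjugate under $\exp\mf g_{>0}$.

\begin{definition}
A \emph{chart} of $y\in\mathsf W$ is a decomposition $y=x+z$, where the connected stabiliser $G$ of $x$ is reductive and $z$ lies in a slice $N$ at $x$. A filtration \emph{belongs} to the chart if it has a splitting in $\mf g$ for which all weights of $z$ are positive. Its \emph{order} is the least of these weights, or $\infty$ if $z=0$.
\end{definition}

\begin{lemma}\label{lem:chart}
If two charts of $y$ have a filtration in common, then they have the same filtrations, with the same orders.
\end{lemma}

\begin{proof}
Let $\m F$ belong to the charts $x+z$ and $x'+z'$, and let $\xi\in\mf g$ split it. Choose a $G$-invariant complement $\mf m$ of $\mf g$ in $\mf{gl}$. The map
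\begin{equation}\label{eq:triang}
\mf m_{>0}\times N_{>0}\to x+\mathsf W_{>0},\qquad(\kappa,z_1)\mapsto e^\kappa(x+z_1),
\end{equation}
is a polynomial isomorphism. Indeed, its component of weight $a$ is $\kappa_ax+(z_1)_a$ plus a polynomial in the components of lower weight. It is equivariant for the centraliser of $\xi$ in $G$.

Let $\m F_1$ belong to the second chart, with order at least $c>0$. Choose commuting splittings $\xi',\xi_1'\in\mf g'$ of $\m F$ and $\m F_1$, and let $\gamma\in\exp\mf{gl}_{>0}$ satisfy $\Ad_\gamma\xi=\xi'$. Comparing the components of $y$ of weight zero gives $x'=\gamma x$. Hence $\xi_1=\Ad_\gamma^{-1}\xi_1'$ lies in $\mf g$ and commutes with $\xi$.

Write $\gamma^{-1}y=x+\gamma^{-1}z'$ as $e^\kappa(x+z_1)$. By equivariance, $\kappa$ and $z_1$ have $\xi_1$-weights at least $c$. Now factor $\gamma e^\kappa=e^{\kappa'}g$, with $\kappa'\in\mf m_{>0}$ and $g\in\exp\mf g_{>0}$. Then $x+z=e^{\kappa'}(x+gz_1)$, so $\kappa'=0$ and $z=gz_1$ by injectivity of \eqref{eq:triang}.

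The element $\Ad_g\xi_1=\Ad_{\gamma e^\kappa}\xi_1$ lies in $\mf g$ and splits $\m F_1$, and $z$ has weights at least $c$ for it. The lemma follows by symmetry.
\end{proof}

Now fix a relatively cscK degeneration $\m X$ of $Y$. Put $\m E=(\pi_*H)^*$, and let $y(b)$ span the Hilbert point of $Y_b$. We shift the indices of filtrations so that the least weight of $y(b)$ is zero.

\begin{lemma}\label{lem:classes}
There are sets $\scr A_b$ of filtrations of $\m E_b$ with the following properties.
\begin{enumerate}
\item Locally on $B$ there are a frame and a holomorphic family of charts $y(b)=x(b)+z(b)$, with $G$ and $N$ constant, whose set of filtrations is $\scr A_b$. Here $x(b)$ is the Hilbert point of $X_b$.
\item Some filtration of $\m E$ by saturated subsheaves lies in $\scr A_b$ for general $b$. If $\m X$ is equivariant, the filtration defined by the $\bb C^*$-action does.
\end{enumerate}
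\end{lemma}

\begin{proof}
The isomorphisms $Y\to\m X_s$ over $B$ form a non-empty scheme of finite type over the field of convergent Laurent series. After a finite base change there is therefore a family of isomorphisms $g(s)$ that is meromorphic at $s=0$. In the equivariant case we use the action.

Let $\m F^a_b$ be the set of values $e(0)$ of those germs $e(s)\in\m E_b$ for which $g(s)e(s)=O(s^a)$. This is a linear condition on finite jets, so over a dense Zariski open set the $\m F_b$ come from a filtration of $\m E$ by subsheaves. By Lemma \ref{lem:chart}, it suffices to construct local families of charts to which every $\m F_b$ belongs.

Locally, write the Hilbert point of $\m X$ as $x(b)+z(b,s)$, with $z(b,0)=0$. Fix a small $s_0\ne0$ and transport the frame to $\m E$ by $g(s_0)$. We may then take $y(b)=x(b)+z(b,s_0)$.

Fix $b$. After multiplication by a scalar function and a further base change, $\gamma(s)=g(s)g(s_0)^{-1}$ carries $y$ to $x+z(s)$. The maps $s\mapsto[\gamma(s),z(s_0)]$ and $s\mapsto[1,z(s)]$ have the same image under \eqref{eq:slice}. They take values where \eqref{eq:slice} is a local isomorphism, and they agree at $s_0$. Hence they agree on the punctured disc, which means that $\gamma(s)\in G$ and $z(s)=\gamma(s)z(s_0)$.

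The Cartan decomposition gives $\gamma=\gamma_1s^\xi\gamma_2$ with $\gamma_1,\gamma_2\in G(\bb C[[s]])$. Up to rescaling and shifting the indices, $\m F_b$ is split by $\Ad_{\gamma_2(0)}^{-1}\xi$. Since $z(s)\to0$, the vector $\gamma_2(0)z(s_0)$ has only positive weights for $\xi$. So $\m F_b$ belongs to the chart.
\end{proof}

\subsection{The degree of a filtration}

Let $\scr C$ be the set of filtrations of $\m E$ by saturated subsheaves which, at a general point $b$, lie in $\scr A_b$ and have order at least one. It is non-empty by Lemma \ref{lem:classes}.

A filtration $\m F\in\scr C$ becomes a filtration by subbundles on some modification $\tB$. The defining condition is closed and analytic in the flag bundle. Indeed, in a chart it asks that $\m F_b$ lie in one of finitely many compact $G$-orbits, and that $z(b)\in\m F^1_b\mathsf W$. So the condition holds at every point of $\tB$ as soon as it holds on a non-empty open set. After a holomorphic change of frame with values in $G$, the filtration is locally split by a constant $\xi\in\mf g$.

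The initial terms $x(b)$ thus define a relatively cscK fibration $X_{\m F}\subset\bb P(\gr\m E)$ over $\tB$, and the grading is a holomorphic section $\xi$ of $\mf g$. Choose a fibrewise cscK metric for which $\xi\in\mf p$. Such metrics exist locally, and they are the sections of a bundle with contractible fibres. Define
\[
\deg\m F=-\int q(\Phi,\xi).
\]
This does not depend on the metric, by \eqref{eq:central}.

Suppose that the weights of $\m F$ are rational, with common denominator $d$. The Rees construction for $d\m F$ gives an equivariant degeneration over $\tB$, locally equal to $x(b)+s^{d\xi}z(b)$. It has order $d$. Its class $v$ is the image of the component of $z$ of weight one, so $\xi v=v$. Conversely, by \eqref{eq:slice}, if $\m X$ is equivariant of order $d$ then it arises in this way from an element of $\scr C$.

The Kodaira--Spencer map from the tangent space of the Hilbert scheme, modulo $\mf{gl}\cdot x$, is $G$-equivariant. By the Euler sequence its kernel embeds in $H^1(\m O_{X_b})$, so the map is injective in weight one.

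\begin{lemma}\label{lem:degW}
If $\m F\in\scr C$ has integer weights, then there is a fibration degeneration over $B$, equal to the one above over $B^\circ$, with $W_1=c\deg\m F$. The constant $c>0$ depends only on the volumes of the base and the fibre.
\end{lemma}

\begin{proof}
Take the closure in the projectivised Rees sheaf on $B\times\bb C$, and normalise. Over $(\tB,\omega_\delta)$, the invariant $\DF$ is the Futaki invariant of the central fibre, that is, the mean of $(\Scal-\widehat S)f_\xi$. The fibre integral of $f_\xi$ is constant on the base. So \eqref{eq:scal} shows that $W_1$ is the mean of $f_\xi\,p_E\Theta_\delta$. Now let $\delta\to0$ and use Lemma \ref{lem:W}(3).
\end{proof}

We say that $\m F'$ \emph{refines} $\m F$ if its flag contains the flag of $\m F$. A reduction $\eta$ of $X_{\m F}$ filters each graded piece of $\m E$, and the preimages in $\m E$ refine the flag of $\m F$. We write $\m F+\eta$ for this flag, weighted by the eigenvalues of $\xi+\eta$, provided that these decrease.

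Suppose that $\m F,\m F'\in\scr A_b$, that $\m F'$ refines $\m F$, and that $\xi'\in\mf g$ splits $\m F'$. Then
\begin{equation}\label{eq:coarse}
\text{the splitting of $\m F$ that is scalar on the eigenspaces of $\xi'$ lies in $\mf g$.}
\end{equation}
To see this, choose commuting splittings of $\m F$ and $\m F'$ in $\mf g$, and conjugate the second one to $\xi'$ by an element of $G$ that preserves the finer flag.

\begin{lemma}\label{lem:add}
Let $\m F\in\scr C$.
\begin{enumerate}
\item If $\m F'\in\scr C$ refines $\m F$, then $\m F'=\m F+\eta$ for a reduction $\eta$ of $X_{\m F}$, and $\deg\m F'=\deg\m F+\deg\eta$.
\item If $\m F$ is rational, then a reduction $\eta$ is compatible if and only if $\m F+\eps\eta\in\scr C$ for small $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), work on a modification on which $\m F'$ is a filtration by subbundles. By \eqref{eq:coarse}, both filtrations are locally split by constant commuting elements $\xi$ and $\xi+\eta_0$ of $\mf g$. These identify both $X_{\m F}$ and $X_{\m F'}$ with the family $x(b)$.

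Let $\phi$ be the metric on $X_{\m F}$. The Hermitian splitting of the filtration induced by $\m F'$ on $\gr_{\m F}\m E$ is $\xi+\eta$, where $\eta=\Ad_\gamma\eta_0$. Here $\gamma$ is a smooth map to the unipotent group generated by the part of $\mf l$ with positive $\eta_0$-weights. So $\eta$ is a reduction. Moreover $\gamma$ is the local expression of the global orthogonal splitting $\gr_{\m F'}\m E\to\gr_{\m F}\m E$. Hence $\phi'=\gamma^*\phi$ is a global fibrewise cscK metric on $X_{\m F'}$, for which the grading is Hermitian.

The pull-back of $\phi_{-t\eta}$ by the holomorphic automorphism $e^{t\eta_0/2}$ is $(\gamma\,e^{-t\eta_0/2}\gamma^{-1}e^{t\eta_0/2})^*\phi$. This tends smoothly to $\phi'$ as $t\to\infty$, and the pull-back of $\eta$ tends to $\eta_0$. Since $|\eta|$ and $q(\eta,\xi)$ are constant, \eqref{eq:basic} and \eqref{eq:central} give
\begin{align*}
-q(\Phi(\phi'),\xi+\eta_0)&=-\lim_{t\to\infty}q(\Phi(-t\eta),\xi+\eta)\\
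&=-q(\Phi(\phi),\xi+\eta)+\langle(\ad\eta)^{-1}\delbar\eta,\delbar\eta\rangle .
\end{align*}
Integrating proves (1).

For (2), the filtration $\m F+\eps\eta$ is split in a chart by $\xi+\eps\eta\in\mf g$. For small $\eps$, the components of $z$ with $\xi$-weight greater than one keep their weights above one. The component of $\xi$-weight one has weights at least one exactly when $\eta$ is compatible.
\end{proof}

\begin{lemma}\label{lem:poly}
Fix the flag of an element $\m F'\in\scr C$, of length $\ell$, and let $\m F_a$ be this flag with weights $a_1\ge\dots\ge a_\ell$. Then $\Pi=\{a\mid\m F_a\in\scr C\}$ is a rational polyhedron that contains no line, and it belongs to a finite list depending only on $\mathsf W$. The function $a\mapsto\deg\m F_a$ is linear on $\Pi$.
\end{lemma}

\begin{proof}
Choose a local chart in which $\m F'$ has a constant splitting in $\mf g$. Then $\bb R^\ell$ acts by scalars on the eigenspaces of this splitting. By \eqref{eq:coarse}, $\Pi$ is cut out by the following conditions:
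\begin{itemize}
\item $a_1\ge\dots\ge a_\ell$;
\item $\chi(a)=0$ for each weight $\chi$ that occurs in some $x(b)$;
\item $\chi(a)\ge1$ for each weight $\chi$ that occurs in some $z(b)$.
\end{itemize}
There are finitely many such systems. There is no line in $\Pi$, since $(1,\dots,1)$ does not annihilate $x(b)$.

On the dense subset where the weights strictly decrease, $X_{\m F_a}$ is fixed and the degree is linear by definition. By Lemma \ref{lem:add}(1), the degree is affine on the segment joining any point of $\Pi$ to a point of this subset. So it is linear on all of $\Pi$.
\end{proof}

We call $\m F\in\scr C$ \emph{critical} if $\deg\m F'\ge\deg\m F$ for every $\m F'\in\scr C$ that refines it.

\begin{proposition}\label{prop:critical}
A critical $\m F$ has a rational refinement in $\scr C$, of the same degree, for which \eqref{eq:OSC} has a tame solution. The solution is smooth if this refinement is a filtration by subbundles on $B$.
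\end{proposition}

\begin{proof}
Among the refinements of the same degree, choose one whose flag is longest, and let $\Pi$ be its polyhedron. The minimum of the degree on $\Pi$ is $\deg\m F$, and it is attained on a face $\Pi_0$. Choose a rational point $a$ in the relative interior of $\Pi_0$. Its weights strictly decrease, since this holds for some point of $\Pi_0$.

Let $\eta$ be a compatible reduction for $\m F_a$. Then $\m F_a+\eps\eta\in\scr C$ refines $\m F$, so $\deg\eta\ge0$ by Lemma \ref{lem:add}. If $\deg\eta=0$, then $\m F_a+\eps\eta$ has the same flag as $\m F_a$, by maximality. So $\eta$ is a scalar on each graded piece, and is therefore holomorphic and central in $\mf l$.

Moreover $a+\eps\eta\in\Pi_0$, so $a-\eps\eta\in\Pi_0$ for small $\eps$. Thus both $\eta$ and $-\eta$ are compatible, and $\eta v=0$. Proposition \ref{prop:HK} now applies.
\end{proof}

\section{Stability and optimal symplectic connections}\label{sec:proofs}

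\subsection{A lower bound}

The next result extends the lower bound of \cite{DS2} to K-semistable fibres. For $d=1$, the expansion used in its proof is that of \cite[Proposition 5.4]{O1}.

\begin{proposition}\label{prop:lower}
Let $\m X$ be a relatively cscK degeneration of $Y\to B$ of order $d$, and let $\phi$ be a fibrewise cscK metric on $X$. Every fibration degeneration $\m Y$ has $W_0\ge0$, and if $W_0=0$ then
\[
W_1\ge-\frac C{L^n}\|\theta\|_{L^1(\omega_B)} .
\]
The constant $C$ does not depend on $\phi$, $\omega_B$ or $L$, and it can be kept fixed when $\m X$ and $\m Y$ are pulled back to a modification.
\end{proposition}

\begin{proof}
In suitable local frames, the Hilbert point of $\m X$ is $x(b)+O(s^d)$. Glue the corresponding connections in the $s$-direction by a partition of unity on $B$. Parallel transport along the real axis places $\m X_s$ in $\bb P(\m E_X)$, at distance $O(s^d)$ from $X$. Extend $\phi$ to $\m O(1)$ and restrict it to $\m X_s$. We obtain metrics $\phi_s$ whose fibrewise K\"ahler structures differ from those of $X$ by $O(s^d)$.

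Let $\widehat S$ be the scalar curvature of the fibres of $X$. Suppose that
\[
\Scal_{\m V}(\phi_s)=\widehat S+s^j\sigma_j+O(s^{j+1}),\qquad d\le j\le2d .
\]
On one fibre, Moser's argument lets us fix the symplectic form, and the complex structure becomes $J_s=J_0+s^d\alpha+O(s^{d+1})$. The scalar curvature is a moment map \cite{Don,Fuj}, and Killing potentials fix $J_0$. So $p_E\Scal(J)$ vanishes to second order at $J_0$, and $p_E\sigma_j=0$ for $j<2d$. We can then remove $\sigma_j$ by adding $s^j\varphi_j$ to $\phi_s$, where $\m D^*\m D\varphi_j=\sigma_j$ on each fibre.

Once $\sigma_d$ has been removed, $\alpha$ lies in the kernel of the linearised scalar curvature. It therefore differs from an element of $\widetilde H^1_b$ by a Hamiltonian direction, which a symplectomorphism removes. Hence $p_E\sigma_{2d}=\nu/2$.

Put $s^{2d}=\lambda/k$. A last correction removes the part of $\lambda\sigma_{2d}+\Theta$ that is fibrewise orthogonal to $\ker\m D$. By \eqref{eq:scal}, the form $\Omega_k=i\del\delbar\phi_s+k\omega_B$ on $\m X_s\cong Y$ satisfies
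\[
\Scal(\Omega_k)=\widehat S+k^{-1}\big(\psi_B+p_E\Theta+\tfrac\lambda2\nu\big)+o(k^{-1}),
\]
for some function $\psi_B$ on $B$.

Choose a positive form $\beta$ on $B$, in a large multiple of $c_1(L)$, such that $\Lambda_{\omega_B}\beta-\psi_B$ is constant. Apply Lemma \ref{lem:calabi} to $\Omega_k$ and $\beta$. The constant $C_{\m Y}$ depends only on $(\m Y,\m H)$. With Lemma \ref{lem:W}(1) we get
\[
W_0+k^{-1}W_1\ge-k^{-1}C_{\m Y}\operatorname{mean}\big|p_E\Theta+\tfrac\lambda2\nu\big|+o(k^{-1}).
\]
All cscK metrics on a fibre are isometric. So the mean over $X_b$ is at most $C|\theta(b)|$, with $C$ independent of $\phi$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A degeneration as in (2) has $W_0=0$, because the Futaki invariant of a cscK manifold vanishes. So (1) implies (2).

Assume (2). By Lemma \ref{lem:degW}, the degree is nonnegative on the rational points of each polyhedron $\Pi$ of Lemma \ref{lem:poly}. It therefore attains its minimum on $\Pi$ at a vertex. Only finitely many polyhedra occur, so all the vertices have a common denominator. By Lemmas \ref{lem:W}(2) and \ref{lem:degW}, the degrees of the vertices, over all flags, lie in a discrete subset of $[0,\infty)$. Hence the degree attains its minimum on $\scr C$. A minimiser is critical, and Proposition \ref{prop:critical} gives (3), with an equivariant degeneration.

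Assume (3), and apply Propositions \ref{prop:approx} and \ref{prop:bounded} with $\xi=0$. For each $\eps$ we can choose a rational $\delta\le\eps$ such that
\[
\|\theta_\delta(u_{\eps,\delta})\|_{L^1(\omega_\delta)}=\eps\|u_{\eps,\delta}\|_{L^1(\omega_\delta)}\le C\eps .
\]
Given $\m Y$, apply Proposition \ref{prop:lower} over $(\tB,\omega_\delta)$ to the normalised main component of its pull-back. We find that $W_0\ge0$. If $W_0=0$, then letting $\eps\to0$ and using Lemma \ref{lem:W}(3) gives $W_1\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
Define $\scr C$ for $Y^t$ using $\m X^t$, and let $\m F\in\scr C$ be the filtration by subbundles that gives $\m X^t$. By Proposition \ref{prop:bounded}, there is a solution at $t=0$ for which $\xi\in\mf p$. Extend it to a smooth family of fibrewise cscK metrics with $\xi\in\mf p$. Then $\|\theta\|_{L^1}\to0$ as $t\to0$, and the curvature of $\gr\m E$ stays bounded.

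Let $\m F'\in\scr C$ refine $\m F$, and let $\Pi$ be its polyhedron. By Lemma \ref{lem:poly}, the tangent cone of $\Pi$ at $\m F$ is generated by rational vectors $\eta_i$ from a finite list independent of $\m F'$ and $t$. We scale them so that $\m F+\eta_i$ lies in $\Pi$ and refines $\m F$. By Lemma \ref{lem:add} they are compatible reductions, and by Lemmas \ref{lem:W}(2) and \ref{lem:degW} their degrees lie in a fixed discrete set.

By \eqref{eq:CW}, $\deg\eta_i\ge-C\|\theta\|_{L^1}$. For small $t$ this forces $\deg\eta_i\ge0$. Hence $\m F$ is critical.

Suppose now that $\deg\m F'=\deg\m F$. Then $\m F'-\m F$ is a positive combination of those $\eta_i$ that have degree zero, and the flag of $\m F'$ is contained in the union of the flags of the corresponding $\m F+\eta_i$. Let $\m S\subset\gr\m E$ be the saturated subsheaf induced by a step of one of these flags, and let $\pi$ be the orthogonal projection onto it. By \eqref{eq:CW}, $\|\delbar\pi\|_{L^2}^2\le C\|\theta\|_{L^1}$.

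Let $\sigma$ be a local generator of $\det\m S\subset\Lambda^{\rk\m S}\gr\m E$. The current $i\del\delbar\log|\sigma|^2+C\omega_B$ is closed and positive, and its trace is at most $|\delbar\pi|^2+C$. If $\m S$ is not a subbundle at some point, then $\sigma$ vanishes there and the current has Lelong number at least one. Monotonicity then gives
\[
c\,r^{2n-2}\le\|\delbar\pi\|_{L^2}^2+Cr^{2n}
\]
for all small $r$, with uniform constants. This is impossible for small $t$. So $\m F'$ is a filtration by subbundles, and Proposition \ref{prop:critical} gives a smooth solution.
\end{proof}

\section{Stable fibrations without optimal symplectic connections}\label{sec:ex}

\subsection{The construction}

Let $\Sigma$ be a curve of genus four without automorphisms, and let $M$ be a line bundle of degree one on $\Sigma$. A non-split extension of $M$ by $M^{-1}$ is stable unless some $M(-p)$ lifts to it. The classes for which this happens form a curve in $\bb PH^1(M^{-2})=\bb P^4$. Let $B$ be $\bb P^1$ or $\bb P^2$, and map $B$ by quadrics to a plane that misses this curve. We obtain an extension
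\[
0\to M^{-1}\to Q\to M\otimes\m O_B(-2)\to0
\]
on $B\times\Sigma$, with class $e$, such that every $Q_b$ is stable.

Choose general $P_1,\dots,P_5\in\operatorname{Pic}^0\Sigma$ and put $Q_i=Q\otimes P_i$. For each $b$ the bundles $Q_{i,b}$ have distinct determinants. For $i\ne j$, the natural map
\[
H^1(M^{-2}P_iP_j^{-1})\to\operatorname{Ext}^1(Q_{j,b},Q_{i,b})
\]
is injective, because $P_iP_j^{-1}$ and $M^2P_iP_j^{-1}$ have no sections. Its source has dimension five.

On $B=\bb P^1$ put $\m V=\m O$. On $B=\bb P^2$ let $\m V$ be the locally free extension $0\to\m O\to\m V\to\m I_p\to0$, where $p$ is a point. This bundle is slope semistable, has $c_1=0$ and $c_2=1$, and is trivial on a general line. In both cases $\m V(1)\cong\m V^*(1)$ is generated by at most five sections. Consider the quiver and the bundles
\[
1\to2\to3\to4,\quad1\to5\to4,\qquad(\m V_1,\dots,\m V_5)=(\m O(1),\m O,\m O,\m O(-1),\m V).
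\]
For each arrow $j\to i$ choose a nonzero
\[
\gamma_{ij}\in H^1(M^{-2}P_iP_j^{-1})\otimes H^0\big(B,\m Hom(\m V_j,\m V_i)(2)\big),
\]
in such a way that the components of $\gamma_{51}$ generate $\m V(1)$ and those of $\gamma_{45}$ generate $\m V^*(1)$. With $\m W=\bigoplus P_i\otimes\m V_i$, let
\[
0\to M^{-1}\otimes\m W\to\m U\to M\otimes\m O_B(-2)\otimes\m W\to0
\]
be the extension with class $e\otimes\mathrm{id}+\sum\gamma_{ij}$. Every set $I$ of vertices that is closed under the arrows gives a subbundle $\m U_I$, and the successive quotients are the $Q_i\otimes\m V_i$. In particular, each $\m U_b$ is semistable of degree zero.

Let $Y=\bb P(\m U)\to B$, polarised by a multiple of $\m O(1)+F/\rk\m U$, where $F$ is the class of a point of $\Sigma$. If the integers $a_i$ increase strictly along the arrows, then multiplying $\gamma_{ij}$ by $s^{a_i-a_j}$ degenerates $Y$ to $\bb P(\bigoplus Q_i\otimes\m V_i)$. This fibration is relatively cscK by the Narasimhan--Seshadri theorem.

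We need one formula. Consider a filtration by subbundles, over a big open set, of $\m U$ or of any bundle built in the same way from the $Q_i$ and bundles $\m V_i$ of total degree zero. Suppose that its graded piece of weight $a\in\bb Z$ is a successive extension of bundles $Q_i\otimes\gr^a\m V_i$. Then the projectivised Rees bundle has
\begin{equation}\label{eq:exW}
W_1=-c\sum_{a,i}a\deg\gr^a\m V_i,\qquad c>0 .
\end{equation}
Indeed, $W_1$ is computed over a general line and depends only on Chern characters. So we may replace the degeneration by the product degeneration of $\bb P(Q\otimes\m W')$, where $\m W'=\bigoplus_{a,i}\gr^a\m V_i$. For this fibration $\mf g=\mf{sl}(\m W')$ is simple, so $q$ is a positive multiple of the trace form. By the proof of Lemma \ref{lem:gauge}, $\Phi$ is the trace-free mean curvature of $\m W'$. Lemma \ref{lem:degW} now gives \eqref{eq:exW}. The same argument applies after pulling back to a curve.

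\subsection{Stability}

\begin{proposition}\label{prop:stable}
The fibration $Y\to B$ is stable.
\end{proposition}

\begin{proof}
Let $\m Y$ be a fibration degeneration with $W_0=0$, and apply Lemma \ref{lem:app} to its geometric generic fibre. The resulting filtration is unique, hence Galois invariant. So $\m Y$ is generically induced by a filtration of $\m U$ by saturated subsheaves of degree zero on the fibres.

Over a big open set these subsheaves have flat quotients. Their fibres are then subsheaves of degree zero of semistable bundles, hence subbundles. A step $\m U'$ of the filtration therefore has successive quotients $Q_i\otimes\m V_i'$, with $\m V'_i\subset\m V_i$. For each arrow $j\to i$, the bundle $\m U$ has a subquotient that is the extension with class $\gamma_{ij}$. Hence $\gamma_{ij}$ maps $\m V_j'$ into $\m V_i'$.

If $\m U'\neq0$, it follows that $\m V_4'=\m V_4$. If $\m U'\ne\m U$, it follows that $\m V_1'=0$. As $\m V$ is semistable, every non-trivial step has $\sum\deg\m V_i'\le-1$. By \eqref{eq:exW} and summation by parts, the projectivised Rees bundle has $W_1>0$ unless the filtration is trivial.

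Suppose first that no component of $\m Y_0$ maps onto a divisor of $B$. Over a big open set, $\m Y$ and the projectivised Rees bundle are then isomorphic in codimension one, compatibly with their polarisations, and so they are isomorphic. Thus either $W_1>0$, or $\m Y$ is trivial over a big open set. This case includes all the degenerations in Theorem \ref{thm:main}(2), so $Y$ is semistable. The same reasoning shows that the pull-back of $Y$ to any double cover of a general line is semistable.

Suppose next that some component of $\m Y_0$ maps onto a divisor. Restrict to a general line $C$, so that a component lies over a point $b\in C$. Let $f:C'\to C$ be a double cover branched at $b$, with ramification divisor $R$, and let $\tau:\m Y'\to\m Y|_C$ be the normalised base change. The logarithmic ramification formula gives
\[
K_{\m Y'/C'\times\bb P^1}+\m Y'_{0,\mathrm{red}}=\tau^*\big(K_{\m Y|_C/C\times\bb P^1}+(\m Y|_C)_{0,\mathrm{red}}\big)-D,
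\]
where $D>0$ is the part of the pull-back of $R$ that lies in $\m Y'_0$. We have $D\cdot\m H^{m+1}>0$, since $\m H$ is relatively ample.

By Lemma \ref{lem:W}(1), the coefficient of $k^{-1}$ in $\MNA(\m Y',\m H+kf^*L)$ is therefore strictly less than $W_1(\m Y|_C)$. This coefficient is nonnegative, by semistability of $f^*Y$ and a base change in $s$. Hence $W_1(\m Y)>0$.
\end{proof}

\subsection{Non-existence}

\begin{proposition}\label{prop:non}
If $Y$ admits a smooth optimal symplectic connection of order $d$, then $B=\bb P^1$ and $d\ge2$.
\end{proposition}

\begin{proof}
Let $\m X\to B\times S$ be the degeneration. We first describe it in terms of the quiver.

Smooth cscK degenerations of a polarised manifold are unique up to isomorphism \cite{CS}. So $X_b$ is the projectivisation of the polystable bundle $\gr\m U_b$. The images of the fibrewise Albanese maps form a family of curves isomorphic to $\Sigma$, which is trivial since $\Sigma$ has no automorphisms. Thus $\m X$ is a projective bundle over $B\times S\times\Sigma$. The obstruction to lifting it to a vector bundle with determinant $\det\m U$ is topological, and it vanishes for $s\neq0$. So $\m X=\bb P(\bb U)$.

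After twisting by a torsion line bundle, $\bb U_s\cong\m U$ for uncountably many $s$. By Grauert's theorem there is then a map $g:\m U\to\bb U$ over $S$ that is an isomorphism for small $s\ne0$.

As $(b',s)\to(b,0)$, any limit of $g(\m U_I)$ in the Quot scheme is a subsheaf of degree zero of the polystable bundle $\bb U_{b,0}$, with the same Jordan--H\"older factors as $\m U_{I,b}$. It is therefore the sum of the isotypic components indexed by $I$. By the Riemann extension theorem, the $g(\m U_I)$ extend to subbundles of $\bb U$. Their successive quotients are $Q_i\otimes\bb V_i$, for bundles $\bb V_i$ on $B\times S$, and $g$ induces maps $g_i:\m V_i\to\bb V_i$. Put $\m V_i^0=\bb V_i|_{s=0}$, so that $X=\bb P(\bigoplus Q_i\otimes\m V_i^0)$. When $\m V_i$ has rank one, $g_i$ is a function of $s$; let $a_i$ be its order at $0$. Dividing $g$ by $g_1$, we may assume that $g_1=1$.

Fix $b$. Since $\Hom(Q_{j,b},Q_{i,b})=0$ for $i\ne j$, there is a unique unipotent gauge in which $\bb U_{b,s}$ has the operator $\delbar+\sum\gamma_{ij}(s)$ with harmonic off-diagonal entries. These entries are holomorphic in $s$, and by uniqueness
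\[
\gamma_{ij}(s)=g_i\gamma_{ij}g_j^{-1}.
\]
Here $\gamma_{ij}$ denotes the entries for $\m U_b$. They represent the given classes on the arrows, and they vanish unless there is a path from $j$ to $i$. The first nonzero Taylor coefficient of $\gamma(s)$ is a nonzero Kodaira--Spencer class. Hence $\gamma(s)=O(s^d)$, and $v_{ij}=\lim s^{-d}\gamma_{ij}(s)$.

It follows that $a_2$, $a_3-a_2$ and $a_4-a_3$ are at least $d$, and so $v_{31}=v_{42}=v_{41}=0$. By the choice of $\gamma_{51}$ we also have $g_5=O(s^d)$. Put $\tau=\lim s^{-d}g_5:\m V\to\m V_5^0$. Then $v_{51}=\tau\gamma_{51}$. Since $\gamma_{45}(s)g_5=g_4\gamma_{45}=O(s^{3d})$, we get $v_{45}\tau=0$.

We now use the equation. Saturated subsheaves $\m V_i'\subset\m V_i^0$ that are preserved by $v$ define a compatible reduction, with $\xi=0$. Its degree is a negative multiple of $\sum\deg\m V'_i$. This follows from \eqref{eq:exW} and from Lemmas \ref{lem:degW} and \ref{lem:add}, applied to the trivial degeneration of $X$. By \eqref{eq:CW},
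\begin{equation}\label{eq:nec}
\sum\deg\m V_i'\le0,
\end{equation}
with equality only if the orthogonal projection onto $\bigoplus\m V_i'$ is holomorphic and commutes with $v$.

The saturation of the image of $\tau$ is killed by $v$, and it has nonnegative degree because $\m V$ is semistable. So equality holds in \eqref{eq:nec}. As this subsheaf contains the image of $v_{51}$, we get $v_{51}=0$. Then $\bigoplus_{i\le4}\m V_i^0$ is preserved by $v$ and has degree zero, so $v_{45}=0$.

Let $B=\bb P^2$. By semicontinuity, $\m V_5^0$ has a nonzero section. The saturated subsheaf that it generates has nonnegative degree and is killed by $v$, so it is a direct summand of degree zero. Hence $\m V_5^0$ is trivial, which contradicts $c_2=1$.

Let $B=\bb P^1$. For $j=1,2,3$, the bundle $\bigoplus_{i\le j}\m V_i^0$ has degree one. By \eqref{eq:nec} it is not preserved by $v$, so $v_{21}$, $v_{32}$ and $v_{43}$ are nonzero. Hence $a_4=3d$. On the other hand, $v_{51}=v_{45}=0$ means that $a_5\ge d+1$ and $a_4-a_5\ge d+1$. Therefore $d\ge2$.
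\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Part (2) follows from Propositions \ref{prop:stable} and \ref{prop:non}.

For (1), take $B=\bb P^1$ and define $Y^t$ by multiplying $\gamma_{51}$ and $\gamma_{45}$ by $t$. For $t\neq0$ both propositions apply. The weights $(a_1,\dots,a_5)=(0,1,2,3,1)$ give a family $\m X^t$ of equivariant degenerations of order one, with a fixed central fibre. For $\m X^0$ we have $v=\gamma_{21}+\gamma_{32}+\gamma_{43}$.

Here $G$ is a torus, so a reduction is a constant vector $(\eta_1,\dots,\eta_5)$, up to a common shift. It is compatible exactly when $\eta_1\le\eta_2\le\eta_3\le\eta_4$, and by \eqref{eq:exW} its degree is a positive multiple of $\eta_4-\eta_1$. Proposition \ref{prop:HK} therefore gives a smooth solution for $\m X^0$.

Finally, the weights $(0,2,4,6,3)$ give a degeneration of $Y^t$ of order two with the same pair $(X,v)$. So $Y^t$ admits an optimal symplectic connection of order two.
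\end{proof}

\appendix
\section{Test configurations of projective bundles}\label{app}

We prove the lemma used in Proposition \ref{prop:stable}. The inequality \eqref{eq:AZ} below is an instance of the method of Abban--Zhuang \cite{AZ}. The $\delta$-invariants of these projective bundles are computed in \cite{BMY}.

\begin{lemma}\label{lem:app}
Let $U$ be a semistable bundle of degree zero and rank $r\geq2$ on a curve $\Sigma$ of genus $g\ge1$. Polarise $\bb P(U)$ by $H=\m O(1)+cF$, where $F$ is a fibre and $0<c<2/r$ is rational. Up to a change of linearisation, every normal ample test configuration with $\DF=0$ is induced by a filtration of $U$ by subbundles of degree zero.
\end{lemma}

\begin{proof}
The bundle $U$ degenerates to a polystable one. On the projectivisation of the latter, the locally product cscK metric makes the trace of a constant curvature form $\omega_\Sigma$ constant. Apply Lemma \ref{lem:calabi} to metrics converging to it. This gives $\MNA+t\,\mathrm J_F\ge0$ for all $t\ge0$. Hence $\mathrm J_F\ge0$, $\MNA=0$, and the central fibre is reduced.

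By \cite[\S\S5--7]{BHJ1}, the components of the central fibre define valuations $w_i$, numbers $\varphi_i$ and masses $m_i>0$ with $\sum m_i=1$. The test configuration gives a section $\sigma$ of $kH$ the weight $\min_i(w_i(\sigma)+k\varphi_i)$. Let $E$ be the limiting mean weight. Write $A(w)$ for the log discrepancy and $S(w)$ for the expected vanishing order. Then $E-\varphi_i\le S(w_i)$. Since $K\equiv-rH+(rc+2g-2)F$, the formula for $\MNA$ reads
\begin{equation}\label{eq:M}
0=\sum m_i\big(A(w_i)-r(E-\varphi_i)\big)+(rc+2g-2)\mathrm J_F .
\end{equation}

We claim that, for a fibre $F$ that meets the centre of a divisorial valuation $w$,
\begin{equation}\label{eq:AZ}
A(w)\ge rS(w)+(1-rc/2)\,w(F).
\end{equation}
Choose a basis of $H^0(kH)$ adapted to both $w$ and $\operatorname{ord}_F$. As $\Sym^kU^*$ is semistable, for each $j\le kc-2g$ the elements of order $j$ along $F$ induce a basis of $H^0(F,\m O(k))$. Discard the other elements, which form a proportion $O(1/k)$.

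The average of the remaining divisors, divided by $k$, has the form $(c/2+o(1))F+D$, and its $w$-value tends to $S(w)$. The restriction $D|_F$ is an average of basis type divisors of $\bb P^{r-1}$, so its log canonical threshold is at least $r-o(1)$. Inversion of adjunction gives $A(w)\ge w(F)+(r-o(1))w(D)$, which proves \eqref{eq:AZ}.

Comparing \eqref{eq:M} and \eqref{eq:AZ}, we find that $w=w_1$ is trivial on $\bb C(\Sigma)$, that $A(w)=rS(w)$, and that $E-\varphi_1=S(w)$.

The last equality implies that every section $\sigma$ has weight exactly $w(\sigma)+k\varphi_1$. Suppose instead that some $\sigma$ has smaller weight. Its initial term is nonzero on a component of the reduced central fibre. So multiples of $\sigma^j$ make up a positive proportion of an adapted basis in degree $2jk$. Each of them gains a multiple of $j$ in passing to the filtration of $w$. This gives $E-\varphi_1<S(w)$, a contradiction. It remains to identify $w$, which we may assume to be non-trivial.

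The valuation $w$ filters $\Sym^kU^*$ by subbundles $\m F^a$, whose Harder--Narasimhan slopes are nonpositive. A semistable bundle of slope $\mu$ has at most $\max(\mu,0)+1$ sections per unit of rank. Hence $S(w)\le S_0(w)$, where $S_0$ is the expected vanishing order on the generic fibre. Let $\bar w$ be an extension of $w$ to the geometric generic fibre $\bb P^{r-1}$. Then
\[
S(w)\le S_0(w)\le S(\bar w)\le A(w)/r,
\]
by K-semistability of $\bb P^{r-1}$, and equality holds throughout.

By \cite[Theorem 4.1]{BX}, $\bar w$ induces a special test configuration with vanishing Futaki invariant. As $\bb P^{r-1}$ is K-polystable, this is a product, so $\bar w$ is monomial. The filtration of $w$ is the intersection of the filtrations of the Galois conjugates of $\bar w$. Two distinct conjugates would be monomial in common coordinates, given by distinct affine functions on the simplex with the same mean. Their minimum would have smaller mean, contradicting $S_0(w)=S(\bar w)$. So $\bar w$ is Galois invariant, and $w$ is induced by a weighted flag of subbundles of $U^*$.

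Suppose that one of these subbundles has negative degree. Then $\sum_a\deg\m F^a\le-\eps k^2\rk\Sym^kU^*$ for some $\eps>0$. The Harder--Narasimhan slopes $\mu$ of the $\m F^a$ lie in $[-Ck,0]$, and on this range $\max(kc+\mu,0)\le kc+\min(1,c/C)\mu$. The bound on sections above then gives $S(w)<S_0(w)$, a contradiction. So all the subbundles have degree zero.
\end{proof}

\end{document}
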